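# Special symplectic holonomy on compact manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every special symplectic connection on a closed manifold is locally symmetric. Cahen and Schwachhöfer proved this for simply connected manifolds. We also determine which special symplectic groups occur as restricted holonomy groups on closed manifolds. Apart from two series and two single groups, they all do, on explicit solvmanifolds.

## 1. Introduction

Following Cahen and Schwachhöfer [CS], a torsion-free symplectic connection in dimension $2n\ge4$ is *special symplectic* if it is

- Bochner–Kähler (of any signature) or Bochner-bi-Lagrangian,
- of Ricci type, or
- a connection with holonomy contained in a special symplectic holonomy group.

Holomorphic connections are included, and complex groups below always refer to them.

The special symplectic holonomy groups are the proper absolutely irreducible subgroups of the symplectic group in the Merkulov–Schwachhöfer classification [MS]. Their complex forms are $SL_2$ on $S^3\mathbb C^2$, $SL_2\cdot SO_m$ on $\mathbb C^2\otimes\mathbb C^m$ ($m\ge3$), and $Sp_6,SL_6,Spin_{12},E_7$ in dimensions $14,20,32,56$. The real forms are listed in [CS, Table 1]. All occur locally. We settle their existence problem on closed manifolds.

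**Previous results.**

- Schwachhöfer [S1] excluded the holonomy $SL(2,\mathbb R)\subset GL(4,\mathbb R)$ on closed manifolds.
- Closed positive definite Bochner–Kähler manifolds are locally symmetric (Bryant [B], following work of Kamishima).
- Invariant Ricci-type connections on compact homogeneous manifolds are locally symmetric if $\pi_1$ is finite or the dimension is four [CGHR].
- Closed *simply connected* special symplectic manifolds are Hermitian symmetric [CS, Theorem D]. This is the strongest general result I know. Its Bochner-flat case is quoted in [BR, Remark 1.5] without the hypothesis on $\pi_1$, but Theorem D assumes it.

**Theorem A.** *Every special symplectic connection on a closed connected manifold is locally symmetric. More precisely, it is flat, or it is real and is the Levi-Civita connection of a locally symmetric pseudo-Kähler metric. In particular, no special symplectic holonomy group is the full holonomy group of a torsion-free connection on a closed manifold.*

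The classification [MS] concerns restricted holonomy groups. For these the symplectic form may be defined only up to scale, and the answer is different.

**Theorem B.** *A special symplectic holonomy group $H$ is the restricted holonomy group of a torsion-free connection on a closed manifold if and only if it is not one of*
$$SL(2,\mathbb R)\,SO(m),\qquad Sp(1)\,SO^*(2m),\qquad SU(1,5),\qquad Spin(2,10).\tag{$*$}$$
*When $H$ occurs, it occurs on a solvmanifold.*

For example, there are closed $56$-manifolds with restricted holonomy $E_{7(7)}$ and $E_{7(-25)}$. The full holonomy group of our real examples is $H\times\mathbb Z$, with $\mathbb Z$ acting by scalars. This is consistent with [S1] and Theorem A.

**Method.** Chrysikos, Cortés and Gregorovič [CCG], building on [MS], encode the curvature of a torsion-free $SO^*(2m)Sp(1)$-structure in one section of the adjoint bundle. They prove local symmetry by showing that a Ricci condition makes this section parallel. We show that compactness makes it parallel, for every special symplectic geometry.

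The local models are those of [CS]. The last step of §5 is the obstruction, familiar from [B], that makes weighted projective spaces singular. Exactness of the symplectic form was used as an obstruction in dimension four in [CGHR]. Homogeneous connections with these holonomies were studied in [S2]; the new point of §6 is the existence of compact quotients.

## 2. Set-up

### Facts from [CS]

Let $\mathbb F=\mathbb R$ or $\mathbb C$. Each geometry above has a connected reductive structure group $H\subset Sp(V,\omega)$, after passing to a finite cover if necessary. Its Lie algebra has an invariant nondegenerate form $(\,,)$ and an equivariant product $\circ:S^2V\to\mathfrak h$ with
$$(\xi,x\circ y)=\omega(\xi x,y),\qquad (x\circ y)z-(x\circ z)y=2\omega(y,z)x-\omega(x,y)z+\omega(x,z)y.\tag1$$

There is a simple Lie algebra
$$\mathfrak g=\mathbb FF\oplus V_-\oplus(\mathbb FZ\oplus\mathfrak h)\oplus V_+\oplus\mathbb FE,$$
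graded in degrees $-2,\dots,2$ by $Z=[F,E]$. Here $V_\pm$ are copies of $V$, $E$ is a long root vector, $\mathfrak h$ commutes with $E$ and $F$, and
$$[E,x_-]=x_+,\qquad [F,x_+]=-x_-,\qquad [x_+,y_-]=x\circ y-\omega(x,y)Z,$$
$$[x_+,y_+]=2\omega(x,y)E,\qquad [x_-,y_-]=2\omega(x,y)F.$$
The form $(\,,)$ extends to a negative multiple of the Killing form, with $(E,F)=\frac12$, $(Z,Z)=-1$ and $(x_+,y_-)=\omega(x,y)$.

A special symplectic connection is analytic. Its curvature is
$$R_\rho(X,Y)=2\omega(X,Y)\rho+X\circ\rho Y-Y\circ\rho X$$
for a unique section $\rho$ of the adjoint bundle. There are a vector field $u$ and a function $f$ with
$$\nabla_X\rho=u\circ X,\qquad \nabla_Xu=(\rho^2+f)X,\qquad df=-2\omega(\rho u,\cdot).\tag2$$
Thus $f+(\rho,\rho)$ is constant, and local symmetry means $u=0$. If the restricted holonomy is a special symplectic holonomy group, then $u\not\equiv0$, since a parallel $\rho$ would be central in the semisimple algebra $\mathfrak h$.

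### Algebraic identities

For $v\in V$ put $e=v\circ v$, $\hat v=ev$, $\lambda=\omega(v,\cdot)$ and $q=q(v)=(e,e)=\omega(\hat v,v)$. Then
$$(v\circ x)v=ex-3\lambda(x)v,\qquad v\circ\hat v=0,\qquad e\hat v=-3qv,\tag3$$
$$\hat v\circ x=6\lambda(x)e-3\,v\circ ex,\qquad \hat v\circ\hat v=3qe,\qquad 3e^2x=-qx\ \text{ for }x\in\{v,\hat v\}^\perp.\tag4$$
Indeed, (3) follows from (1) and $[e,e]=0$. Expanding $[v\circ x,e]=-[e,v\circ x]$ by equivariance gives the first identity of (4). For the other two, put $x=\hat v$ in it, or apply it to $v$.

### Development

This is the development of [CS], in the form we need. On the associated bundle with fibre $\mathfrak g$ put
$$A=F+\rho+u_++fE,\qquad \Theta(X)=X_-+(\rho X)_++\omega(u,X)E,\qquad D=\nabla+\operatorname{ad}\Theta.$$
Substitution of (1) and (2) gives
$$DA=0,\qquad R^D=2\omega\otimes\operatorname{ad}A,\qquad D_XE=-X_+,\qquad [A,E]=Z.\tag5$$

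Let $G$ be the group of $\mathbb F$-points of the adjoint group of $\mathfrak g$. All values of $A$ are conjugate to one element $a\ne0$. Let $L\subset G$ be its centralizer, with Lie algebra $\mathfrak l$. The $G$-frames $\phi$ with $\phi(a)=A$ form a principal $L$-bundle $\mathcal L$, on which $D$ has curvature $2\omega\otimes a$.

Locally, choose $\tau$ with $d\tau=2\omega$, and a section $\phi$ of $\mathcal L$ parallel for the flat connection $D-\tau\otimes\operatorname{ad}A$. Put $\mu=2\phi^{-1}E$. Let $\mathcal O_{\mathbb C}$ be the complex adjoint orbit of $E$, and set
$$\mathcal X=\{y\in\mathcal O_{\mathbb C}:(a,y)=1\}.$$
This is the complement of a hyperplane section in the flag variety $\mathbb P\mathcal O_{\mathbb C}$, so it is smooth, affine and irreducible. By (5),
$$(p,t)\longmapsto e^{t\operatorname{ad}a}\mu(p)\tag6$$
is a local diffeomorphism to $\mathcal X(\mathbb F)$. Two such charts differ by an element of $L$ and a $p$-dependent shift of $t$. Hence $L$-invariant functions, vector fields and densities on $\mathcal X$ descend to $M$.

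For $b\in\mathfrak l$, the local section $B=\phi(b)$ is $D$-parallel. The $F$, $V_-$ and $Z$ components of $[A,B]=0$ force
$$B=h_bA+\Theta(X_b)+K_b,\qquad h_b=(b,\mu),\quad K_b\in\mathfrak h.$$
From $DB=0$ and the brackets we obtain
$$dh_b=2\omega(X_b,\cdot),\quad \nabla X_b=K_b,\quad \nabla_YK_b=R(Y,X_b),\quad h_{[b,c]}=2\omega(X_b,X_c).\tag7$$
So $X_b$ is an infinitesimal automorphism. Up to sign, it corresponds under (6) to the action of $b$. The function $h_b$ is constant only if $b\in\mathbb Fa$, and it is globally defined if $L$ fixes $b$. The map $b\mapsto K_b(p)$ identifies the stabilizer $\mathfrak l_{\mu(p)}$ isometrically with
$$\mathfrak h_p=\{\xi\in\mathfrak h:[\xi,\rho(p)]=0,\ \xi u(p)=0\}.$$

## 3. Theorem A: reduction to elliptic $a$

In §§3–5, $M$ is closed and connected.

**Lemma 1.** *In the real case, $a$ is elliptic, hyperbolic or nilpotent. In the complex case, it is semisimple or nilpotent.*

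*Proof.* Otherwise $a=b+c$, where $b$ is a Jordan component of $a$ and $b,c\ne0$. Then $h_b$ is global and nonconstant. This is impossible in the holomorphic case.

In the real case, consider a critical point of $h_b$ with value $t$. There $K_b=\phi((1-t)b-tc)$ commutes with $E$, and so do its Jordan components. Since $[A,E]\ne0$, we get $t\in\{0,1\}$. Thus $K_b=\phi(b)$ at a minimum and $K_b=-\phi(c)$ at a maximum.

The Hessian $2\omega(K_b\cdot,\cdot)$ is semidefinite at a minimum, so $b$ is not hyperbolic. Hence $a$ has no hyperbolic component, and we may take $b$ nilpotent and $c$ elliptic. Along some sequence of times tending to infinity, the differential of the flow of $X_b$ at the maximum tends to the identity. Affine transformations depend continuously on their 1-jet at one point, so the same holds at the minimum. But there the differentials form a nontrivial unipotent one-parameter group. ∎

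**Lemma 2.** *Either the connection is flat, or $\mathbb F=\mathbb R$ and $a$ is elliptic.*

*Proof.* Suppose that $a$ is real hyperbolic or complex semisimple. Choose an algebraic character $\chi$ of the connected reductive group $L_{\mathbb C}$ with $d\chi(a)\ne0$. Via $\log|\chi|$, the bundle $\mathcal L$ induces a principal $\mathbb R$-bundle with curvature $2\operatorname{Re}(d\chi(a)\omega)$. This is an exact symplectic form on $M$, a contradiction.

Suppose that $a$ is nilpotent. Complete it to an $\mathfrak{sl}_2$-triple, with weight decomposition $\mathfrak g=\bigoplus_{|j|\le k}\mathfrak g_j$, where $a\in\mathfrak g_2$ and $\mathfrak g_k\neq0$. Then $L=L_0\ltimes\exp\mathfrak n$, where $L_0$ is reductive and $\mathfrak n=\mathfrak l\cap\mathfrak g_{>0}$.

Reduce $\mathcal L$ to $L_0$, and split its connection form as $\eta+\nu$, with values in $\mathfrak l_0\oplus\mathfrak n$. Then $\eta$ is flat and $d^\eta\nu+\frac12[\nu,\nu]=2\omega\otimes a$. Evaluation on $\nu$ is therefore a morphism of differential algebras
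$$(\Lambda^\bullet(\mathfrak n/\mathbb Fa)^*)^{L_0}\longrightarrow\Omega^\bullet(M;\mathbb F).$$
Choose an $L_0$-invariant $\sigma\in\mathfrak n^*$ with $\sigma(a)=1$. The image of $d\sigma$ is cohomologous to $-2\omega$, and $[\omega]^n\ne0$. By complete reducibility, $(d\sigma)^n$ is not exact in $\Lambda^\bullet(\mathfrak n/\mathbb Fa)^*$.

For any $p$, the functional $\sigma_p(b)=h_b(p)$ also takes the value $1$ on $a$. So $d\sigma_p$ is cohomologous to $d\sigma$ in this complex, and $(d\sigma_p)^n\neq0$. By (7), the vectors $X_c(p)$ with $c\in\mathfrak n$ span $T_pM$.

Every $b\in\mathfrak g_k$ commutes with $\mathfrak n$, so (7) now gives $X_b=0$. Thus $\mathfrak g_k=\mathbb Fa$ and $k=2$. Consequently $\operatorname{ad}_A^2E=2F-u_+-2fE$ is a multiple of $A$. This forces $\rho=0$. ∎

## 4. Isotropy algebras in the elliptic case

In §§4–5, $a$ is elliptic, so $L$ is reductive. It may be noncompact and act nonproperly. The following lemma substitutes for properness.

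**Lemma 3.** *For every $p\in M$:*

1. *The form $(\,,)$ is nondegenerate on $\mathfrak h_p$. Equivalently, $L_{\mu(p)}$ is reductive.*
2. *Let $\mathcal S_p\subset T_pM$ be an $\mathfrak h_p$-invariant complement of $\{X_b(p):b\in\mathfrak l\}$. Every point near $p$ is moved into $\exp_p\mathcal S_p$ by the time-one flow of a small $X_b$. If $w\in\mathcal S_p$ is small, every $X_b$ vanishing at $\exp_pw$ also vanishes at $p$.*
3. *The connected group generated by $\mathfrak h_p$ has bounded orbits on $\mathcal S_p$.*

*Proof.* **Generic orbits are closed.** Let $\pi:\mathcal X\to\mathcal X/\!/L_{\mathbb C}$ be the affine quotient. By Luna's slice theorem [Lu], the quotient has a smooth dense affine open subset $Y$, defined over $\mathbb R$, over which $\pi$ is smooth with fibres $L_{\mathbb C}\times_SU$. Here $S$ is a fixed reductive subgroup and $U$ is an $S$-module with only constant polynomial invariants.

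Call points over $Y$ *generic*. The map $\pi$ descends to $M$. It restricts to a proper submersion from the open dense set of generic points to $Y(\mathbb R)$.

The Kirillov–Kostant volume form induces invariant volume forms on $\mathcal X$ and on the generic fibres. The Euler field of $L_{\mathbb C}\times_SU$ is invariant and has constant divergence $\dim U$. Over a real point, average it with its complex conjugate. The result descends to a compact fibre in $M$, with the same divergence. Hence $U=0$.

Generic stabilizers are thus reductive, and $(\,,)$ is nondegenerate on their Lie algebras. So $(\,,)$ defines a density on each generic real orbit, and hence on each generic fibre in $M$.

**An upper volume bound.** By reductivity, every algebraic vector field on $Y$ lifts to an invariant field on $\pi^{-1}Y$. The flows of real lifts preserve these densities. The volume of the fibres in $M$ is therefore locally constant on $Y(\mathbb R)$. It is bounded, because $Y(\mathbb R)$ has finitely many components. Hence $\mu=\mu(p)$ has a neighbourhood $\Omega\subset\mathcal X(\mathbb R)$ with
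$$\operatorname{vol}(\Omega\cap Ly)\le C\qquad\text{for all generic }y.\tag8$$

**A lower volume bound.** Fix a left-invariant Riemannian metric on $L$, and a compact identity neighbourhood $Q$ with $Q\mu\subset\Omega$. For generic $y$, let $\delta(y)$ be the ratio of the density defined by $(\,,)$ to the Riemannian density on $\mathfrak l_y$. It is bounded above.

The stabilizers $L_y$ are real algebraic sets of fixed dimension and bounded degree. So their numbers of components are bounded by some $N$. By Crofton's formula, the Riemannian volumes of $Q^{-1}Q\cap L_y$ are also bounded. Integration over the fibres of $L\to Ly$ gives constants $c,c'>0$ with
$$\operatorname{vol}(Qy)\ge c/\delta(y)\ge c'\qquad\text{for all generic }y.\tag9$$

**Proof of 1.** Take generic $y_j\to\mu$ such that $\mathfrak l_{y_j}$ converges to some $\mathfrak s\subset\mathfrak l_\mu$. By (8) and (9), $\delta(y_j)$ is bounded away from zero, so $\mathfrak s$ is nondegenerate. Hence the orthogonal projections of $\mathfrak l$ onto $\mathfrak l_{y_j}$ converge to the projection onto $\mathfrak s$.

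These projections lie in one $L_{\mathbb C}$-orbit, and this orbit is closed. Indeed, the projection onto the Lie algebra of a reductive subgroup is Hermitian for a suitable compact form. It therefore has minimal norm in its orbit, and the Kempf–Ness criterion applies [KN]. The $L$-orbits are open in the real locus of a complex orbit. After moving $y_j$ by elements of $L$ tending to $1$, we may thus assume $\mathfrak l_{y_j}=\mathfrak s$.

Let $S^0\subset L_\mu$ be the connected group with Lie algebra $\mathfrak s$. For compact $Q'\subset L_\mu$ we have $QQ'y_j\subset\Omega$ for large $j$. So $QQ'S^0/S^0$ has volume at most $NC$. By (9), each set $QgS^0/S^0$ has volume at least $c'$. If $L_\mu/S^0$ were noncompact, infinitely many such sets with $g\in L_\mu$ would be disjoint. Hence
$$L_\mu/S^0\ \text{ is compact.}\tag{10}$$

The radical of $(\,,)$ on $\mathfrak l_\mu$ is the Lie algebra of the unipotent radical of $L_\mu$. For $b$ in it, the polynomial curve $e^{t\operatorname{ad}b}y_j$ is bounded by (10), hence constant. Thus $b\in\mathfrak s\cap\mathfrak s^\perp=0$.

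**Proof of 2.** The fields $X_b$ vanishing at $p$ are linear in normal coordinates, so they are tangent to $\exp_p\mathcal S_p$. Near $p$, a complementary space of fields maps isomorphically onto the normal spaces of this slice. Both assertions follow.

**Proof of 3.** For a dense set of small $w\in\mathcal S_p$, the point $\exp_pw$ is generic. By analyticity, so is $\exp_p(w/j)$ for large $j$. By part 2, these points all have the stabilizer $\mathfrak s=\{b\in\mathfrak l_\mu:K_bw=0\}$. Applying (10) to this sequence shows that the orbit of $w$ is bounded. Such $w$ span $\mathcal S_p$. ∎

Suppose $u(p)=0$. Then $A=(F+fE)+\rho$ is elliptic in $\mathfrak{sl}_2\oplus\mathfrak h$, so $f(p)>0$ and $\rho(p)$ is elliptic. Also, $[X_b,u]=0$ gives $(\rho^2+f)X_b(p)=0$. Hence Lemma 3 implies:
$$\text{if }u(p)=0,\text{ then }\mathfrak h_p\text{ generates a bounded group on }N_p:=\operatorname{im}(\rho^2+f).\tag{11}$$

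## 5. Theorem A: the elliptic case

At a critical point of $f$ we have $\rho u=0$. So $\rho$ is central in $\mathfrak h_p$, and is semisimple by Lemma 3. Moreover,
$$-\tfrac12\operatorname{Hess}f(X,X)=(u\circ X,u\circ X)+\omega(\rho(\rho^2+f)X,X).\tag{12}$$

### Step 0. Type $G_2$ does not occur

Here $\mathfrak h=\mathfrak{sl}_2(\mathbb R)$ and $V=S^3\mathbb R^2$. The stabilizer in $\mathfrak h$ of a nonzero cubic consists of nilpotent elements. So if $u\ne0$ at an extremum of $f$, then $\mathfrak h_p=0$, $\rho=0$ and $u\circ V=\mathfrak h$. This makes (12) indefinite. Thus $u=0$ at both extrema.

By (11), $\rho\neq0$ there. Its eigenvalues are $\pm is,\pm3is$ for some $s>0$. The roots of $\mathfrak g$ take the values $\pm2i\sqrt f$, $\pm2is$, $\pm i\sqrt f\pm is$, $\pm i\sqrt f\pm3is$ on $A$.

Suppose $a$ is regular. Then $L$ is abelian and $\mathfrak l$ consists of elliptic elements. A maximum of a nonconstant $h_b$ gives a nonzero elliptic $K_b$ with $\omega(K_b\cdot,\cdot)$ semidefinite. But on binary cubics this form has signature $(2,2)$.

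Suppose $a$ is singular. Then $f=s^2$ or $f=9s^2$, according as a short or a long root vanishes on $a$. Together with $f+(\rho,\rho)=(a,a)$, this gives the same value of $f$ at both extrema. So $f$ is constant, and (12) gives $\rho(\rho^2+f)=0$. This contradicts the eigenvalues of $\rho$.

From now on $\mathfrak g$ is not of type $G_2$, and $p$ is a maximum of $f$. We will prove
$$u(p)=0\quad\text{and}\quad N_p=0.\tag{13}$$
Given (13), uniqueness for the system (2) along curves gives $u\equiv0$ and $\rho^2=-f<0$. Then $\omega(\rho\cdot,\cdot)$ is a parallel pseudo-Kähler metric, and Theorem A follows. So suppose that (13) fails.

### Step 1. A distinguished plane

We find a Cartan subalgebra $\mathfrak t\ni\rho(p)$ of $\mathfrak h$, and a symplectic plane $\Pi\ni u(p)$ on which $\mathfrak t$ acts by infinitesimal rotations. For any Cartan subalgebra, the weights $\nu$ of $V_{\mathbb C}$ are nonzero and have multiplicity one. This is because $\theta/2+\nu$ is a root of $\mathfrak g$, where $\theta$ is the root of $E$.

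*If $u(p)=0$*, take any $\mathfrak t\ni\rho$. By (11) its weights on $N_p\ne0$ are imaginary. Let $\Pi\subset N_p$ be the real plane of a pair of weights $\pm\nu$.

*If $u(p)\neq0$*, put $V'=\ker\rho$, a symplectic subspace containing $u$. By (1), $u\circ V'$ is the orthogonal complement of $\mathfrak h_p$ in the centralizer of $\rho$. It is nondegenerate by Lemma 3, hence positive definite by (12). With $e=u\circ u$, identity (3) gives
$$0\le(u\circ X,u\circ X)=\omega(eX,X)-3\omega(u,X)^2\qquad(X\in V').$$
So $e\ne0$ and $q(u)=(e,e)>0$. By (3) and (4), $e$ is elliptic and $\Pi:=\operatorname{span}(u,\hat u)=\ker(e^2+3q)$. Any $\mathfrak t$ containing the commuting semisimple elements $\rho$ and $e$ will do.

Let $\mathfrak t_0\subset\mathfrak t\cap\mathfrak h_p$ be the kernel of the action of $\mathfrak t$ on $\Pi$. The roots of $\mathfrak g$ vanishing on $\mathfrak t_0$ form an irreducible system of rank two containing $\theta$. Its type is $A_2$ or $C_2$.

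In both cases $\Pi$ is the common kernel of $\mathfrak t_0$ in $V$. The centralizer of $\mathfrak t_0$ in $\mathfrak h$ is an orthogonal sum $\mathfrak t_0\oplus\mathfrak h'$, where $\mathfrak h'\cong\mathfrak{so}(2)$ in type $A_2$ and $\mathfrak h'\cong\mathfrak{sl}(\Pi)$ in type $C_2$. By (1), $\Pi\circ\Pi\subset\mathfrak h'$.

### Step 2. A totally geodesic surface

The fields $X_b$ are global on the universal cover $\widetilde M$. Let $\Sigma$ be the component, through a lift of $p$, of the common zero set of the fields corresponding to $\mathfrak t_0$. It is a totally geodesic surface and a closed subset of $\widetilde M$.

By (7), the corresponding $K_b$ are parallel along $\Sigma$, so the decomposition above persists. The field $u$ is tangent to $\Sigma$ and complete. Write $\rho=\rho^0+\rho'\in\mathfrak t_0\oplus\mathfrak h'$. Then $\rho^0$ is parallel on $\Sigma$, and $f+(\rho',\rho')$ is a constant $\alpha$.

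There are a function $c$ on $\Sigma$ and a polynomial $P$ such that
$$u(c)=P(c),\qquad \nabla u=\tfrac12P'(c)\operatorname{id}\quad\text{on }T\Sigma.\tag{14}$$
We construct them in each type.

*Type $A_2$.* Choose the generator $J$ of $\mathfrak h'$ such that $J^2=-1$ on $T\Sigma$ and $g=\omega(J\cdot,\cdot)$ is positive. By (1), $X\circ Y=3g(X,Y)J$ and $(J,J)=\frac13$. Write $\rho'=cJ$. Then
$$f=\alpha-\tfrac13c^2,\qquad dc=3g(u,\cdot),\qquad \nabla u=\alpha-\tfrac43c^2.$$
Differentiating $u(c)=3|u|^2$ gives (14), with $P$ cubic. Also $q(u)=3|u|^4=P(c)^2/3$.

*Type $C_2$.* By (1), $(X\circ Y)X'=\omega(X,X')Y+\omega(Y,X')X$ on $T\Sigma$, and $(\rho',\rho')=\det\rho'$. Here $q$ vanishes on $\Pi$, so we are in the case $u(p)=0$.

Put $f_0=f(p)>0$ and $f_1=\det\rho'(p)\geq0$. If $\rho'(p)=0$, then $\mathfrak{sl}(\Pi)\subset\mathfrak h_p$, contradicting (11). So $f_1>0$. Also $f_1\ne f_0$, because $\Pi\subset N_p$. Now $\det\rho'=f_0+f_1-f$ and $\nabla u=2f-f_0-f_1$. Differentiating $u(f)=-2\omega(\rho u,u)$ gives (14), with
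$$c=f,\qquad P(c)=2(c-f_0)(c-f_1).$$

In both types, $P(c)\ne0$ at some point near $p$. Let $\gamma$ be the trajectory of $u$ through such a point. Since $f$ is bounded, $c(\gamma(t))$ tends to distinct consecutive roots $c_\pm$ of $P$ as $t\to\pm\infty$.

### Step 3. The trajectory converges at both ends

We treat $t\to+\infty$; the other end is identical. Choose $t_j\to+\infty$ such that the images of $\gamma(t_j)$ in $M$ converge to a point $p_1$. By Lemma 3(2), local automorphisms close to the identity move these images to points $\exp_{p_1}w_j$, with $w_j\in\mathcal S_{p_1}$ and $w_j\to0$.

The transported fields of $\mathfrak t_0$ vanish at $\exp_{p_1}w_j$, hence also at $p_1$. Their common zero set is therefore a totally geodesic disc $\Sigma_j$ containing the segment $\sigma_j(s)=\exp_{p_1}(sw_j)$, $0\le s\le1$. Near $\sigma_j(1)$ this disc is a copy of a piece of $\Sigma$. So Step 2 holds on it, with the same $\alpha$ and $P$.

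We claim that $u(p_1)=0$. In type $A_2$, continuity gives $3|u|^4=q(u)=0$ at $p_1$. In type $C_2$, it gives $f(p_1)=c_+$. Then $\omega(\rho'u,u)=0$ and $\det\rho'>0$ at $p_1$, and the claim follows again.

By (14), along $\sigma_j$ we have
$$u=\Big(\int_0^s\tfrac12P'(c)\,ds\Big)\,\sigma_j'(s).$$
The integrand is an eigenvalue of $\rho^2+f$. It is nonzero at $s=0$, since otherwise uniqueness for (2) would give $u=0$ along $\sigma_j$. By continuity of the spectrum, it has constant sign on $\sigma_j$ for large $j$.

Thus $\sigma_j((0,1])$ is the image of the forward or the backward half of $\gamma$ starting at $\gamma(t_j)$. For large $j$ it is the forward half, since the oscillation of $f$ on $\sigma_j$ tends to zero, whereas $f\circ\gamma$ is nonconstant. So $\gamma$ converges in $M$, and hence in $\widetilde M$.

We obtain limits $p_\pm\in\Sigma$ with $u(p_\pm)=0$ and $P'(c_\pm)\neq0$.

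### Step 4. Comparison of periods

Put $\xi=Ju$ in type $A_2$ and $\xi=\rho u$ in type $C_2$. Up to a constant factor, $\xi$ is the Hamiltonian field of $c$ on $\Sigma$. By (2), $[u,\xi]=0$. The points $p_\pm$ are nondegenerate centres of $\xi$, with angular frequencies
$$\tfrac12|P'(c_\pm)|\quad\text{in type }A_2,\qquad\qquad |f_0-f_1|\sqrt{f_0+f_1-c_\pm}\quad\text{in type }C_2.$$
The flow of $u$ preserves $\xi$, so the minimal period of the $\xi$-orbit through $\gamma(t)$ is independent of $t$. Letting $t\to\pm\infty$ shows that the two frequencies agree.

In type $A_2$, this puts the third root of the cubic $P$ midway between the consecutive roots $c_\pm$. In type $C_2$, it gives $f_0=f_1$. Both are contradictions. This proves (13) and Theorem A. ∎

## 6. Theorem B: the compact examples

Let $H$ be a special symplectic holonomy group not in $(*)$.

**A null vector.** There is $v\in V$ with
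$$q(v)=0,\qquad \hat v\neq0.$$
Since $dq_v=4\omega(\hat v,\cdot)$, this asks for a regular zero of the invariant quartic.

For $SL(2,\mathbb C)SO(m,\mathbb C)$ and its real forms $SL(2,\mathbb R)SO(r,s)$ with $rs\ne0$, the quartic is a multiple of the Gram determinant of a pair of vectors. Take a non-null vector and a nonzero null vector orthogonal to it.

The remaining real groups are $SL(2,\mathbb R)$, $Sp(6,\mathbb R)$, $SL(6,\mathbb R)$, $SU(3,3)$, $Spin(6,6)$, $Spin^*(12)$, $E_{7(7)}$ and $E_{7(-25)}$. For these and their complexifications, $V$ is the Freudenthal module $\mathbb F\oplus\mathcal J\oplus\mathcal J\oplus\mathbb F$. Here $\mathcal J$ is $\mathbb F$ or the algebra of Hermitian $3\times3$ matrices over a composition algebra. The value $q(t,0,B,0)$ is a nonzero constant times $t\det B$, so $v=(0,0,1,0)$ works.

By (3), $v$ and $\hat v$ are independent. Choose $x$ with $\omega(\hat v,x)=1$ and $\lambda(x)=0$. Then $(\hat v\circ x)v=-v$ by (1). So the algebraic stabilizer of the line $\mathbb Fv$ acts on it by a character defined over $\mathbb F$ with nonzero differential. This character is nontrivial on a split torus. Hence there is $b\in\mathfrak h$, diagonalizable with rational eigenvalues, such that $bv=v$.

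**The group and its lattice.** Define
$$\Lambda(x)=v\circ x+\lambda(x)(2b+\operatorname{id})\in\mathfrak h\oplus\mathbb F\operatorname{id},$$
$$[x,y]_{\mathfrak r}=\Lambda(x)y-\Lambda(y)x=2\big(\omega(x,y)v+\lambda(x)by-\lambda(y)bx\big).$$
Choose $w$ with $bw=-w$ and $\lambda(w)=1$, and put $V_0=\{v,w\}^\perp$. Then $v$ is central, and
$$[x,y]_{\mathfrak r}=2\omega(x,y)v,\qquad [w,x]_{\mathfrak r}=2bx\qquad(x,y\in V_0).$$
So $V$ with this bracket is the Lie algebra of a solvable group $\mathcal R=\mathbb F\ltimes\operatorname{Heis}(V_0)$.

Split $V_0$ into symplectic planes on which $b=\operatorname{diag}(r_i,-r_i)$, with $r_i\in\mathbb Q$. Choose $t_0>0$ such that every $e^{2t_0r_i}$ is an integer power of $(3+\sqrt5)/2$. In a suitable symplectic basis, $e^{2t_0b}$ acts on each plane by a power of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$.

If $\mathbb F=\mathbb R$, the integer span of this basis and $v$ exponentiates to a cocompact lattice $\Gamma_0\subset\operatorname{Heis}(V_0)$. Then $\Gamma=t_0\mathbb Z\ltimes\Gamma_0$ is a cocompact lattice in $\mathcal R$. If $\mathbb F=\mathbb C$, use the span over $\mathbb Z[i]$. Also replace $t_0\mathbb Z$ by $t_0\mathbb Z+it_1\mathbb Z$, where $t_1>0$ satisfies $e^{2it_1b}=1$.

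**The connection.** The formula $\nabla_xy=\Lambda(x)y$ on left-invariant fields defines a torsion-free connection, which descends to $\Gamma\backslash\mathcal R$. Equivariance, (1) and (3) give
$$[v\circ x,v\circ y]=\tfrac12(ex\circ y-ey\circ x)+\omega(x,y)e-2\lambda(x)\,v\circ y+2\lambda(y)\,v\circ x.$$
Also $[b,v\circ y]=v\circ y+v\circ by$ and $\lambda([x,y]_{\mathfrak r})=0$. Therefore
$$R(x,y)=[\Lambda(x),\Lambda(y)]-\Lambda([x,y]_{\mathfrak r})=R_\rho(x,y),\qquad \rho=-\tfrac12e.$$
Using (4), we get $\nabla_xR=R_\xi$ with
$$\xi=[\Lambda(x),\rho]-2\lambda(x)\rho=\tfrac13\,\hat v\circ x.\tag{15}$$

**The holonomy.** By Ambrose–Singer, the holonomy algebra $\mathfrak k$ is an $\mathbb F$-subspace of $\mathfrak h$. It contains the values of $\nabla R$, and it is normalized by every $\Lambda(x)$. Let $\eta\in\mathfrak k^\perp\subset\mathfrak h$. We show that $\eta=0$.

Write $z=\hat v$, so that $z\circ z=0$ and $ez=0$. Let $x\odot y$ denote the endomorphism $\omega(x,\cdot)y+\omega(y,\cdot)x$. It vanishes only if $x=0$ or $y=0$.

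By (1), $\eta$ is orthogonal to all values of $R_\xi$ exactly when $\xi\eta+\eta\xi=2(\xi,\eta)\operatorname{id}$. Thus
$$(z\circ x)\eta+\eta(z\circ x)=2\omega(\eta z,x)\operatorname{id}\qquad\text{for all }x.$$
Apply this to $z$. Since $z\circ z=0$, we have $z\circ\eta z=0$ and $\omega(z,\eta z)=0$. Then (1) reduces the result to $z\odot\eta z=0$. So $\eta z=0$, and
$$z\circ\eta x=[\eta,z\circ x]=-2(z\circ x)\eta.$$
Another application of (1) gives
$$(z\circ\eta x)y+2(z\circ\eta y)x=2\omega(z,x)\eta y-4\omega(x,\eta y)z.\tag{16}$$
Exchanging $x$ and $y$ and solving, we find
$$3\,z\circ\eta x=4\,z\odot\eta x-2\omega(z,x)\eta.$$

Hence $\zeta=z\odot\eta x$ lies in $\mathfrak h$. As $\zeta v\in\mathbb Fz$, we have $[\zeta,e]=2v\circ\zeta v=0$. On the other hand, $[e,\zeta]=z\odot e\eta x$. So $\rho\eta=0$ for every $\eta\in\mathfrak k^\perp$.

Commute this identity with $\Lambda(x)$, which normalizes $\mathfrak k^\perp$. By (15) we get $(z\circ x)\eta=0$. The left side of (16) therefore vanishes, leaving $\omega(z,x)\eta y=-2\omega(\eta y,x)z$ for all $x$. Thus $\eta y=cz$ with $c=-2c$, and $\eta=0$.

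So the closed manifold $\Gamma\backslash\mathcal R$ has restricted holonomy $H$. ∎

## 7. Theorem B: the excluded groups

For $H$ in $(*)$, the algebra $\mathfrak g$ is of Hermitian type:

| $H$ | $\mathfrak g$ | $n$ | restricted roots |
|---|---|---|---|
| $SL(2,\mathbb R)SO(m)$ | $\mathfrak{so}(2,m+2)$ | $m$ | $C_2$ |
| $Sp(1)SO^*(2m)$ | $\mathfrak{so}^*(2m+4)$ | $2m$ | $C_{(m+2)/2}$ or $BC_{(m+1)/2}$ |
| $SU(1,5)$ | $\mathfrak e_{6(-14)}$ | $10$ | $BC_2$ |
| $Spin(2,10)$ | $\mathfrak e_{7(-25)}$ | $16$ | $C_3$ |

Suppose that a closed manifold $M$ has restricted holonomy $H$. The subgroup $\mathbb R_+H$ has finite index in the normalizer of $H$ in $GL(V)$. After passing to a finite cover, the full holonomy lies in $\mathbb R_+H$. Section 2 applies on $\widetilde M$, and each deck transformation multiplies $\omega$ by a constant $t>0$. By Theorem A, some $t$ differs from $1$.

Rescaling $\omega$ by $t$ replaces $A$ by $t^{-1}t^{-\operatorname{ad}Z/2}A$. So $a$ is conjugate to $t^{-1}a$, and is nilpotent. Use the grading $\mathfrak g=\bigoplus_{|j|\le k}\mathfrak g_j$ from Lemma 2. The $V_-$ component of $\operatorname{ad}_A^3E$ is $3u_-\not\equiv0$, so $k\ge3$.

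Write the grading element in standard restricted-root coordinates as $(m_1\ge\dots\ge m_r\ge0)$. Then $k=2m_1$. Simple roots take values at most $2$ on the neutral element of an $\mathfrak{sl}_2$-triple. Hence $k\le4r-2$ in type $C_r$, and $k\le4r$ in type $BC_r$. By the table,
$$k\le n+2,\quad\text{except when }\mathfrak g=\mathfrak{so}(2,5)\text{ and }(m_1,m_2)=(3,1).\tag{17}$$

**Lemma 4.** *The integer $k$ is even, and $\psi=(\operatorname{ad}_A^kE,E)$ is not identically zero.*

*Proof.* The form $\beta(y,z)=(\operatorname{ad}_a^ky,z)$ on $\mathfrak g_{-k}$ is nondegenerate and $(-1)^k$-symmetric. We have $4\psi=\beta(\mu_{-k},\mu_{-k})$. Up to a nonzero factor, $\beta(y,z)=(wy,z)$, where $w$ is the Weyl element of the triple.

Let $\mathcal O$ be the connected real orbit containing $\mu$. In a Hermitian Lie algebra, $\mathcal O$ generates a minimal invariant convex cone, which lies in its dual [V]. So $(\,,)$ has one sign on $\overline{\mathcal O}\times\overline{\mathcal O}$.

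The projection of $\mathcal O$ to $\mathfrak g_{-k}$ spans $\mathfrak g_{-k}$. It lies in $\overline{\mathcal O}$, as one sees by flowing along the grading and rescaling. Thus $\beta$ has one sign on a spanning set and cannot be skew. So $k$ is even.

If $\psi\equiv0$, then by Zariski density $\beta(y,y)=0$ on $\mathcal O_{\mathbb C}\cap\mathfrak g_{-k}^{\mathbb C}$. We exclude this.

*Orthogonal types.* The orbit $\mathcal O_{\mathbb C}$ consists of the bivectors of isotropic planes. Let $U$ be the lowest weight space of the triple in the vector representation.

If $\dim U\ge2$, then $\mathfrak g^{\mathbb C}_{-k}=\Lambda^2U$. On decomposable elements, $\beta$ is a nonzero multiple of the Gram determinant of the nondegenerate form $\langle w\cdot,\cdot\rangle$ on $U$. This does not vanish identically.

If $\dim U=1$, then $\mathfrak g^{\mathbb C}_{-k}=U\wedge U'$, where $U'$ is the next weight space. Its weight is negative because $k\geq3$. So every nonzero element of $\mathfrak g^{\mathbb C}_{-k}$ lies in $\mathcal O_{\mathbb C}$, and $\beta$ would vanish.

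*Exceptional types.* Let $s$ be the number of $m_i$ equal to $m_1$. If $s=1$, then $\mathfrak g_{-k}$ is spanned by a long root vector, and we are done. If $s=3$, the only weights are $0,\pm k$, contradicting $a\in\mathfrak g_2$.

If $s=2$, then $\mathfrak g_{-k}$ is a Lorentzian space of dimension $2d=8$ or $10$, whose nonzero complex null vectors lie in $\mathcal O_{\mathbb C}$. So $\beta$ would be Lorentzian and have negative determinant.

The common normalizer of $\mathfrak g_{\pm k}$ in the complex adjoint group is a connected Levi subgroup, acting on $\mathfrak g^{\mathbb C}_{-k}$ through $\mathbb C^*SO(2d,\mathbb C)$. A real element of it scales the Lorentz form by some $c>0$, so it has determinant $c^d>0$. Let $\vartheta$ be a Cartan involution reversing the grading. It is inner, so $\vartheta w$ is such an element. Since $(\vartheta\cdot,\cdot)$ is definite, $\beta$ has positive determinant, a contradiction. ∎

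Put $T=\operatorname{ad}_A^{k-1}$, which is skew and $D$-parallel. Define a vector field $W$ by letting $W_-$ be the $V_-$ component of $TE$.

**Lemma 5.** *We have $W\psi=-4\psi^2$ and $\operatorname{div}W=-(2n+4)\psi$.*

*Proof.* The $F$ coefficient of $TE$ is $0$ and its $Z$ coefficient is $\psi$. So $W_+=2\psi E-[TE,E]$. The elements $\operatorname{ad}_A^kE$ and $TE$ have weights at least $k$ and $k-2>0$, so they commute. By (5),
$$W\psi=-2(\operatorname{ad}_A^kE,W_+)=-4\psi^2.$$

Let $T_1\in\operatorname{End}V$ be the component of $T$ from $V_+$ to $V_-$. Differentiating $\omega(X,W)=(X_+,TE)$ gives
$$\nabla W=-\psi\operatorname{id}+(TE)_{\mathfrak h}-T_1.$$
The operator $\operatorname{ad}E\circ T$ strictly raises weights, so its trace is zero. In the $Z$-grading this trace is $\operatorname{tr}T_1-2\psi-2\psi$, with contributions from $V_+$, $E$ and $Z$. Hence $\operatorname{tr}T_1=4\psi$. ∎

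Put $\kappa=n/(k-2)$. Where $\psi\ne0$, Lemma 5 gives
$$d\big(\psi^{-1}|\psi|^\kappa\,\iota_W\omega^n\big)=-(4\kappa+2n)\,|\psi|^\kappa\omega^n.\tag{18}$$
Rescaling $\omega$ by $t$ multiplies both $\psi$ and $W$ by $t^{2-k}$. So both forms in (18) descend to $M$.

Choose a positive smooth function on $\widetilde M$ with the same transformation law as $\psi$. Dividing $\psi$ and $W$ by it gives a function $\Psi$ and a field $W_0$ on $M$. Fix an auxiliary Riemannian metric on $M$. We claim that
$$|\Psi|^{\kappa-1}|W_0|\ \text{ is bounded on }\{\Psi\ne0\}.\tag{19}$$

This is clear if $\kappa\ge1$. By (17), the only other case is $\mathfrak{so}(2,5)$ with $k=6$ and $\kappa=\frac34$. There all weights are even, $\mathfrak g_6=\mathbb Rb$ for a long root vector $b$, and $\mathfrak g_4\subset[\mathfrak g,b]$. Choose the sign of $b$ so that $(b,\cdot)\ge0$ on $\mathcal O$.

The function $\psi$ is a nonzero multiple of $(b,\mu)^2$. The coordinates of $\mu_{-4}$ are first derivatives of the nonnegative function $(b,\cdot)$ on $\mathcal O$, so they are locally $O((b,\mu)^{1/2})$. Since $\operatorname{ad}_a^5\mu$ depends only on $\mu_{-6}$ and $\mu_{-4}$, we get $W=O(|\psi|^{1/4})$ locally. This proves (19).

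Finally, multiply (18) by $\chi(\Psi/\varepsilon)$, where $\chi$ is smooth, vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. Apply Stokes' theorem on $M$. By Lemma 5, $|W_0\Psi|\le C|\Psi|(|\Psi|+|W_0|)$. So by (19) the term containing $d\chi$ is uniformly bounded. It is supported in $\{\varepsilon\le|\Psi|\le2\varepsilon\}$, whose measure tends to zero with $\varepsilon$. Therefore
$$\int_M|\psi|^\kappa\omega^n=0,$$
contradicting Lemma 4. This completes the proof of Theorem B. ∎
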